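\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\n}{\nabla}
\newcommand{\ld}{\lambda}
\newcommand{\AVR}{\operatorname{AVR}(g)}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Payne--P\'olya--Weinberger inequalities]{Sharp Payne--P\'olya--Weinberger inequalities and universal eigenvalue bounds on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
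We prove that the Dirichlet eigenvalues of any bounded open subset of a complete noncompact manifold with nonnegative Ricci curvature satisfy $\lambda_{k+m}\le(2m+1)^2\lambda_k$. The constant is optimal for every $m$ and in every dimension. In particular $\lambda_{k+1}\le 9\lambda_k$, and equality forces the manifold to be a twisted cylinder. When the volume growth is Euclidean, we bound all ratios $\lambda_{k+1}/\lambda_l$ in terms of $k/l$, the dimension and the asymptotic volume ratio. This bound has the Weyl growth, with a coefficient that is optimal up to an absolute factor on every such manifold. When the manifold contains a line, we show that the sequence $\sqrt{\lambda_k}$ is subadditive.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<\ld_1(\Omega)\le\ld_2(\Omega)\le\cdots$ be the eigenvalues, repeated according to multiplicity, of the problem
\begin{equation*}
\begin{cases}
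-\Delta u=\ld u, & \text{in}\quad\Omega,\\
u=0, & \text{on}\quad\partial\Omega,
\end{cases}
\end{equation*}
on a bounded domain $\Omega\subset\R^n$. In 1956, Payne, P\'olya and Weinberger \cite{PPW} discovered that their ratios obey bounds which do not depend on $\Omega$. In the $n$-dimensional form due to Thompson \cite{Thompson}, their inequality reads
\begin{equation}\label{PPW}
\ld_{k+1}(\Omega)\le\Big(1+\frac4n\Big)\ld_k(\Omega).
\end{equation}
In 1992, Ashbaugh and Benguria \cite{AB92} used Chiti's comparison theorem to show that the ball maximizes $\ld_2/\ld_1$. The same constant is now known to bound $\ld_{k+1}/\ld_k$ for $k\le4$ (see \cite{SZ,Shi}), and for all $k$ in the plane \cite{HSZZ}. For distant indices, Cheng and Yang \cite{CY} obtained in 2007 the estimate
\begin{equation}\label{ChengYang}
\ld_{k+1}(\Omega)\le\Big(1+\frac4n\Big)k^{\frac2n}\ld_1(\Omega),
\end{equation}
whose growth in $k$ is that of Weyl's law.

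The proofs of these results use the Euclidean coordinate functions, and the versions on Riemannian manifolds depend on the available substitute. Those of Chen and Cheng \cite{CC} and of El Soufi, Harrell and Ilias \cite{EHI} contain the mean curvature of an isometric immersion. Those of do Carmo, Wang and Xia \cite{dCWX} require special functions, such as a function with unit gradient and bounded Laplacian. Edelen's estimate \cite{Edelen} uses an upper bound for the sectional curvature. Under the sole assumption of nonnegative Ricci curvature, Liu \cite{Liu} proved a dimension-free bound $\mu_k\le Ck^2\mu_1$ for the eigenvalues of a closed manifold; see also Tang and Zhang \cite{TZ} for sharp ratios of the lowest Neumann eigenvalues of convex domains. These results concern the whole space. They do not apply to the Dirichlet problem on an arbitrary subset, whose boundary satisfies no curvature condition.

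From now on $(M,g)$ is a connected, complete, noncompact Riemannian manifold without boundary, of dimension $n\ge2$ and with nonnegative Ricci curvature. Its asymptotic volume ratio is
\[
\AVR=\lim_{r\to\infty}\frac{\abs{B_x(r)}}{\omega_nr^n}\in[0,1],
\]
where $\omega_n$ is the volume of the Euclidean unit ball. For $\AVR>0$, Chen and Li \cite{ChenLi} derived the theorems of Talenti, Faber--Krahn and Chiti on $(M,g)$ from Brendle's isoperimetric inequality \cite{Brendle}. In $\R^n$ the next step after Chiti's theorem is the Payne--P\'olya--Weinberger inequality, but on $(M,g)$ there are no coordinate functions with which to take it. Our first theorem determines the optimal inequality of this kind on the whole class of manifolds.

\begin{thm}\label{thm:main}
Let $(M,g)$ be a complete noncompact $n$-dimensional Riemannian manifold with nonnegative Ricci curvature, and let $\Omega\subset M$ be a nonempty bounded open set. Then
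\begin{equation}\label{ineq:main}
\ld_{k+m}(\Omega)\le(2m+1)^2\,\ld_k(\Omega),\qquad k,m\ge1.
\end{equation}
In particular, $\ld_k(\Omega)\le(2k-1)^2\ld_1(\Omega)$. For every $m\ge1$ and $n\ge2$, the supremum of $\ld_{1+m}/\ld_1$ over all such pairs $(M,\Omega)$ equals $(2m+1)^2$ and is attained. The supremum over the pairs with $\AVR>0$ is the same.
\end{thm}

The extremal manifolds are the following ones. Let $N$ be a closed connected $(n-1)$-dimensional manifold with nonnegative Ricci curvature, and let $\iota$ be an isometric involution of $N$ without fixed points. We call
\[
(N\times\R)\big/\big((p,t)\sim(\iota p,-t)\big)
\]
a \emph{twisted cylinder}, and we write $T_R$ for its subset $\{\abs t<R\}$. The flat M\"obius strip is the simplest example.

\begin{cor}\label{cor:nine}
Under the assumptions of Theorem \ref{thm:main},
\begin{equation}\label{ineq:nine}
\ld_{k+1}(\Omega)\le9\,\ld_k(\Omega),\qquad k\ge1.
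\end{equation}
If $\Omega$ is connected and equality holds, then $k=1$, the manifold is isometric to a twisted cylinder, and $\Omega$ coincides with some $T_R$ up to a null set. Conversely, on every twisted cylinder $\ld_2(T_R)=9\ld_1(T_R)$ for all large $R$.
\end{cor}

\begin{rem}
Noncompactness is essential. On the complement of a shrinking ball in a closed manifold, $\ld_2/\ld_1$ tends to infinity.
\end{rem}

Theorem \ref{thm:main} is deduced from a converse to Dirichlet bracketing, Proposition \ref{prop:cut}. It says that if $\Omega$ is cut along \emph{any} level set of a Busemann function, then no eigenvalue below $\ld$ is lost, provided that the eigenvalues of the two pieces are counted up to levels $\mu$ and $\nu$ with $\mu^{-1/2}+2\nu^{-1/2}=\ld^{-1/2}$.

In contrast with \eqref{PPW}, the constant $9$ does not improve with the dimension. In contrast with \eqref{ChengYang}, the growth in Theorem \ref{thm:main} is quadratic. Our second theorem shows that Euclidean volume growth restores both Euclidean features.

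\begin{thm}\label{thm:AVR}
Under the assumptions of Theorem \ref{thm:main}, suppose that $\AVR>0$. Then for all $1\le l\le k$,
\begin{equation}\label{ineq:AVR}
\frac{\ld_{k+1}(\Omega)}{\ld_l(\Omega)}\le1+16\left[\left(\frac{4k}{l\,\AVR}\right)^{\frac2n}-1\right].
\end{equation}
\end{thm}

\begin{cor}\label{cor:AVR}
Under the assumptions of Theorem \ref{thm:AVR}, for every $k\ge1$,
\begin{align}
\ld_{k+1}(\Omega)&\le\Big(1+\frac{40}{n}\log\frac4{\AVR}\Big)\ld_k(\Omega),\label{ineq:PPW-AVR}\\
\ld_{k+1}(\Omega)&\le16\Big(\frac{4k}{\AVR}\Big)^{\frac2n}\ld_1(\Omega).\label{ineq:CY-AVR}
\end{align}
\end{cor}

\begin{rem}
The order $1/n$ in \eqref{ineq:PPW-AVR} is attained by Euclidean balls. Inequality \eqref{ineq:CY-AVR} is optimal up to an absolute factor on \emph{every} manifold to which it applies. Indeed, Weyl's law and Cheng's bound $\ld_1(B_x(r))\le j_{\frac n2-1,1}^2r^{-2}$ \cite{Cheng}, where $j_{\frac n2-1,1}$ is the first positive zero of $J_{\frac n2-1}$, give
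\[
\liminf_{r\to\infty}\lim_{k\to\infty}\frac{\ld_{k+1}(B_x(r))}{k^{2/n}\ld_1(B_x(r))}\ge\frac{c_n}{\AVR^{2/n}},\qquad
c_n=\frac{4\pi^2}{\omega_n^{4/n}j_{\frac n2-1,1}^2},
\]
and $c_n\to4e^{-2}$ as $n\to\infty$. We make no claim that the numbers $16$ and $40$ are optimal, and we do not determine the best constants for a prescribed value of $\AVR$.
\end{rem}

The equality case of \eqref{ineq:nine} requires a better estimate on manifolds with two ends. The one we prove appears to be new even for domains in $\R^n$, $n\ge2$.

\begin{thm}\label{thm:line}
Under the assumptions of Theorem \ref{thm:main}, suppose that $(M,g)$ contains a line. Then
\begin{equation}\label{ineq:line}
\sqrt{\ld_{k+l}(\Omega)}\le\sqrt{\ld_k(\Omega)}+\sqrt{\ld_l(\Omega)},\qquad k,l\ge1.
\end{equation}
For every $k$, $l$ and $n$, equality is attained by a domain in a cylinder.
\end{thm}

\begin{rem}
Thus $\ld_{mk}\le m^2\ld_k$ and $\ld_{k+1}-\ld_k\le2\sqrt{\ld_1\ld_k}+\ld_1$ for every Euclidean domain. The first inequality was proved by Ashbaugh and Benguria \cite{AB89} for Schr\"odinger operators with nonnegative potential on an interval. The conjecture that $\ld_{2k}/\ld_k$ never exceeds the value of $\ld_2/\ld_1$ for the ball was recently disproved by He, Tang and Zhang \cite{HTZ}.
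\end{rem}

Section \ref{Prelim} collects the facts on Busemann functions and on the heat kernel that we use. Section \ref{pf:main} contains the converse bracketing inequality and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:line} and Corollary \ref{cor:nine} are proved in Section \ref{pf:line}, and Theorem \ref{thm:AVR} and Corollary \ref{cor:AVR} in Section \ref{pf:AVR}.

\section{Preliminaries}\label{Prelim}

Integrals are taken over $M$ with respect to the Riemannian volume unless otherwise indicated. Functions in $H^1_0(\Omega)$ are extended by zero, and they are real except in the proof of Theorem \ref{thm:line}. We set
\[
Q_\ld(f)=\int\big(\abs{\n f}^2-\ld\abs f^2\big),\qquad \cN(\Omega;\ld)=\#\{j:\ld_j(\Omega)\le\ld\},
\]
with the convention $\ld_j(\emptyset)=\infty$. By the min-max principle, $\cN(\Omega;\ld)$ is the largest dimension of a subspace of $H_0^1(\Omega)$ on which $Q_\ld\le0$.

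\subsection{Busemann functions}

Fix a ray $c:[0,\infty)\to M$ and let
\[
b(x)=\lim_{t\to\infty}\big(t-d(x,c(t))\big).
\]
The function $b$ is $1$-Lipschitz, and from every point there issues a ray along which $b$ increases at unit speed. Hence $\abs{\n b}=1$ almost everywhere, and every level set of $b$ has measure zero. By Cheeger and Gromoll \cite{CG}, $\Delta b\ge0$ in the sense of distributions. Approximating $f$ by functions in $C_c^\infty(\Omega)$, we obtain
\begin{equation}\label{subharmonic}
\int\big\langle\n\big(S(b)f^2\big),\n b\big\rangle\le0
\end{equation}
for every Lipschitz function $S:\R\to[0,\infty)$ and every $f\in H^1_0(\Omega)$. We write
\[
\Omega_s=\Omega\cap\{b<s\},\qquad \Omega^s=\Omega\cap\{b>s\}.
\]

\begin{lem}\label{lem:slab}
For $s<t$ we have $\ld_1(\Omega\cap\{s<b<t\})\ge\frac14(t-s)^{-2}$.
\end{lem}

\begin{proof}
Let $f\in H_0^1(\Omega\cap\{s<b<t\})$. With $S(b)=(b-s)^+$, inequality \eqref{subharmonic} gives $\norm f_2^2\le2(t-s)\norm f_2\norm{\n f}_2$.
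\end{proof}

\subsection{The heat kernel}

Let $P_t=e^{t\Delta}$ be the heat semigroup of $M$ and $p_t(x,y)$ its kernel. The comparison theorem of Cheeger and Yau \cite{ChY} and the gradient estimate of Li and Yau \cite{LY} state that
\begin{equation}\label{heat}
p_t(x,x)\ge(4\pi t)^{-\frac n2},\qquad \abs{\n_xp_t}^2\le p_t\,\partial_tp_t+\frac n{2t}\,p_t^2.
\end{equation}
The function $\int p_t(x,z)^2dz=p_{2t}(x,x)$ is nonincreasing in $t$. Integrating the second inequality in $z$ at $t=\tau/2$ therefore yields
\begin{equation}\label{heat-energy}
\int\abs{\n_xp_{\tau/2}(x,z)}^2dz\le\frac n\tau\,p_\tau(x,x).
\end{equation}

Suppose now that $\theta:=\AVR>0$. Brendle's inequality and Schwarz rearrangement lead to the sharp logarithmic Sobolev inequality of Balogh, Krist\'aly and Tripaldi \cite{BKT}: if $w\in H^1(M)$ and $\norm w_2=1$, then
\[
\int w^2\log w^2\le\frac n2\log\Big(\frac{2}{\pi en}\int\abs{\n w}^2\Big)-\log\theta.
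\]
By concavity of the logarithm, for every $\varepsilon>0$,
\begin{equation}\label{LSI}
\int w^2\log w^2\le4\varepsilon\int\abs{\n w}^2-\frac n2\log(4\pi\varepsilon)-n-\log\theta.
\end{equation}
The next lemma is the standard consequence of \eqref{LSI} obtained by Gross's method, in the optimized form of Bakry, Concordet and Ledoux \cite{BCL}. We recall the computation in order to fix the constants.

\begin{lem}\label{lem:hyper}
Let $\psi(\sigma)=\sigma\log\sigma-(1-\sigma)\log(1-\sigma)$, with $\psi(0)=0$. For $0\le\sigma_0<\sigma_1<1$ and $t>0$,
\[
\norm{P_t}_{L^{1/\sigma_1}\to L^{1/\sigma_0}}\le\left[\theta\Big(\frac{4\pi t}{\sigma_1-\sigma_0}\Big)^{\frac n2}\right]^{-(\sigma_1-\sigma_0)}e^{-\frac n2(\psi(\sigma_1)-\psi(\sigma_0))}.
\]
\end{lem}

\begin{proof}
We may assume $\sigma_0>0$ and pass to the limit afterwards. Let $0\le h\in C_c^\infty(M)$ be nonzero, and put $a=(\sigma_1-\sigma_0)/t$ and $\sigma=\sigma_1-as$. Let $w$ be the multiple of $(P_sh)^{1/(2\sigma)}$ with $\norm w_2=1$. By \eqref{LSI} with $\varepsilon=\sigma(1-\sigma)/a$,
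\begin{align*}
\frac d{ds}\log\norm{P_sh}_{1/\sigma}&=a\int w^2\log w^2-4\sigma(1-\sigma)\int\abs{\n w}^2\\
&\le-a\Big(\log\theta+\frac n2\log\frac{4\pi}a+\frac n2\psi'(\sigma)\Big),
\end{align*}
because $\psi'(\sigma)=2+\log(\sigma(1-\sigma))$. Now integrate over $0\le s\le t$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{pf:main}

We first construct a multiplier which cuts a function into two pieces along a level set of $b$. As in \cite{AB92}, it is the quotient of a model function by a model ground state. Identities with a nonnegative remainder for the Euclidean Bessel quotient appear in \cite{SZ,HSZZ}, and Lemma \ref{lem:form} is an analogue of them. What makes it work here is that the uncontrolled measure $\Delta b$ enters with a favorable sign.

Fix $\alpha>1$ and $\beta>2$ with $\frac1\alpha+\frac2\beta=1$, and put $t_*=\frac\pi{2\alpha}=\frac\pi2-\frac\pi\beta$. Define
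\[
F(t)=\begin{cases}
\alpha^{-1}\cos\alpha t, & 0\le t\le t_*,\\
-\beta^{-1}\sin\beta(\frac\pi2-t), & t_*\le t\le\frac\pi2,
\end{cases}
\qquad
\kappa(t)=\begin{cases}\alpha^2,&t<t_*,\\ \beta^2,&t>t_*.\end{cases}
\]
Both branches of $F$ vanish at $t_*$ with slope $-1$. Thus $F$ is $C^1$, and $F''=-\kappa F$ away from $t_*$. Set
\begin{equation}\label{def:G}
G(t)=\begin{cases}
1/\alpha, & t\le0,\\
F(t)/\cos t, & 0<t<\frac\pi2,\\
-1, & t\ge\frac\pi2.
\end{cases}
\end{equation}
This function is Lipschitz, positive for $t<t_*$ and negative for $t>t_*$. Moreover $\abs G<1$ on $(-\infty,\frac\pi2)$, since $\cos\alpha t\le\cos t$ on $[0,t_*]$ and $\sin\beta y<\beta\sin y$ for $0<y\le\pi/\beta$. Finally, let $S=0$ outside $(0,\frac\pi2)$, and let
\[
S(t)=\frac{F(t)F'(t)+\sin t\cos t}{\cos^2t},\qquad0<t<\frac\pi2 .
\]
With $y=\frac\pi2-t$, twice the numerator equals
\[
\sin2t-\frac{\sin2\alpha t}\alpha\quad\text{for } t\le t_*,\qquad\qquad
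\sin2y-\frac{\sin2\beta y}\beta\quad\text{for } t\ge t_*.
\]
Here $2\alpha t\le\pi$, $2y<\pi$ and $2\beta y\le2\pi$. Both expressions are positive, because $\frac{\sin x}x$ is strictly decreasing on $(0,\pi]$ and nonpositive on $[\pi,2\pi]$. They are $O(t^3)$ and $O(y^3)$ respectively. Hence $S$ is Lipschitz on $\R$ and
\begin{equation}\label{Spositive}
S>0\quad\text{on}\quad(0,\tfrac\pi2).
\end{equation}

\begin{lem}\label{lem:form}
Let $G^\pm=\max(\pm G,0)$. For every $f\in H_0^1(\Omega)$,
\begin{equation}\label{identity}
\begin{aligned}
Q_1(f)&-Q_{\alpha^2}\big(G^+(b)f\big)-Q_{\beta^2}\big(G^-(b)f\big)\\
={}&(1-\alpha^{-2})\int_{\{b<0\}}\abs{\n f}^2+\int_{\{0<b<\frac\pi2\}}\big(1-G(b)^2\big)\abs{\n f+f\tan b\,\n b}^2\\
&+(\beta^2-1)\int_{\{b>\frac\pi2\}}f^2-\int\big\langle\n\big(S(b)f^2\big),\n b\big\rangle,
\end{aligned}
\end{equation}
and each of the four terms on the right, taken with its sign, is nonnegative.
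\end{lem}

\begin{proof}
We omit the argument $b$ of $G$, $S$, $\kappa$ and their derivatives. Since $\abs{\n b}=1$, we have almost everywhere
\begin{equation}\label{pointwise}
\begin{aligned}
&\abs{\n f}^2-f^2-\abs{\n(Gf)}^2+\kappa G^2f^2+\langle\n(Sf^2),\n b\rangle\\
&\quad=(1-G^2)\abs{\n f}^2+2(S-GG')f\langle\n f,\n b\rangle+(S'-1-G'^2+\kappa G^2)f^2.
\end{aligned}
\end{equation}
The right side equals $(1-\alpha^{-2})\abs{\n f}^2$ on $\{b<0\}$ and $(\beta^2-1)f^2$ on $\{b>\frac\pi2\}$.

On $(0,\frac\pi2)$ we have $F'/\cos t=G'-G\tan t$, and therefore
\[
S-GG'=(1-G^2)\tan t.
\]
Differentiating $S\cos^2t=FF'+\sin t\cos t$ gives
\begin{align*}
S'&=2S\tan t+(G'-G\tan t)^2-\kappa G^2+1-\tan^2t\\
&=1+G'^2-\kappa G^2+(1-G^2)\tan^2t.
\end{align*}
So on $\{0<b<\frac\pi2\}$ the right side of \eqref{pointwise} is $(1-G^2)\abs{\n f+f\tan b\,\n b}^2$. Integration proves \eqref{identity}. The signs follow from $\abs G\le1$, \eqref{Spositive} and \eqref{subharmonic}.
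\end{proof}

\begin{prop}\label{prop:cut}
Let $\ld,\mu,\nu>0$ satisfy $\mu^{-1/2}+2\nu^{-1/2}=\ld^{-1/2}$. Then for every bounded open set $\Omega\subset M$ and every $s\in\R$,
\begin{equation}\label{ineq:cut}
\cN(\Omega;\ld)\le\cN(\Omega_s;\mu)+\cN(\Omega^s;\nu).
\end{equation}
\end{prop}

\begin{proof}
After rescaling the metric we may assume $\ld=1$, $\mu=\alpha^2$ and $\nu=\beta^2$. After adding a constant to $b$ we may assume $s=t_*$. Consider the linear map
\[
f\longmapsto\big(G^+(b)f,\;G^-(b)f\big).
\]
It sends $H_0^1(\Omega)$ into $H^1_0(\Omega_s)\oplus H_0^1(\Omega^s)$. Indeed, it is bounded in $H^1$, and for $f\in C_c^\infty(\Omega)$ the functions $(G^\pm(b)-\varepsilon)^+f$ have compact support in the respective sets and converge to $G^\pm(b)f$ as $\varepsilon\to0$. The map is injective because $\{b=s\}$ has measure zero.

By Lemma \ref{lem:form}, it carries a subspace on which $Q_1\le0$ to a subspace of the same dimension on which $Q_\mu\oplus Q_\nu\le0$. The min-max principle for the operator $(-\Delta_{\Omega_s}-\mu)\oplus(-\Delta_{\Omega^s}-\nu)$ gives \eqref{ineq:cut}.
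\end{proof}

\begin{lem}\label{lem:cont}
For each $j$, the function $\ell_j(s)=\ld_j(\Omega_s)^{-1/2}$ is nondecreasing and continuous on $\R$.
\end{lem}

\begin{proof}
Monotonicity is clear. We show that $\ell_j(s)\ge\ell_j(t)-6(t-s)$ for $s<t$, and we may assume that the right side is positive. Apply Proposition \ref{prop:cut} to $\Omega_t$ with
\[
\ld^{-1/2}=\ell_j(t),\qquad\nu^{-1/2}=3(t-s),\qquad\mu^{-1/2}=\ell_j(t)-6(t-s).
\]
The last term of \eqref{ineq:cut} vanishes by Lemma \ref{lem:slab}. Hence $\ld_j(\Omega_s)\le\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove \eqref{ineq:main} for all $k$ and all $\Omega$ by induction on $m$, starting from the trivial case $m=0$. Let $m\ge1$ and put
\[
\ld=\ld_k(\Omega),\qquad\mu=\Big(\frac{2m+1}{2m-1}\Big)^2\ld,\qquad\nu=(2m+1)^2\ld.
\]
These numbers satisfy the hypothesis of Proposition \ref{prop:cut}. The function $\ell_1$ vanishes for very negative $s$, and equals $\ld_1(\Omega)^{-1/2}>\mu^{-1/2}$ for large $s$. By Lemma \ref{lem:cont} there is a smallest $s_0$ with $\ld_1(\Omega_{s_0})=\mu$. The induction hypothesis, applied to $\Omega_{s_0}$ with $k=1$, gives
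\begin{equation}\label{left}
\ld_m(\Omega_{s_0})\le(2m-1)^2\mu=\nu.
\end{equation}

For $s<s_0$ we have $\cN(\Omega_s;\mu)=0$. Proposition \ref{prop:cut} then shows that $\ld_k(\Omega^s)\le\nu$. Since $\Omega_s$ and $\Omega^s$ are disjoint open subsets of $\Omega$,
\[
\ld_{k+m}(\Omega)\le\max\{\ld_m(\Omega_s),\ld_k(\Omega^s)\}\le\max\{\ld_m(\Omega_s),\nu\}.
\]
Letting $s\uparrow s_0$ and using Lemma \ref{lem:cont} and \eqref{left}, we obtain \eqref{ineq:main}.

We turn to optimality. The eigenfunctions of $T_R$ in a twisted cylinder are the eigenfunctions of $N\times(-R,R)$ which are invariant under $(p,t)\mapsto(\iota p,-t)$. Those which are constant on $N$ are $\cos\frac{(2j-1)\pi t}{2R}$, $j\ge1$. The remaining eigenvalues exceed the first positive eigenvalue of $N$. Hence for large $R$,
\begin{equation}\label{model}
\ld_j(T_R)=\frac{(2j-1)^2\pi^2}{4R^2},\qquad1\le j\le m+1,
\end{equation}
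and equality holds in \eqref{ineq:main} with $k=1$. In any dimension we can take $N=\mathbb S^{n-1}$ with the antipodal map.

For examples with Euclidean volume growth, let $0<\varepsilon<1$ and equip $\R^n$ with the metric
\[
g_\varepsilon=dr^2+h_\varepsilon(r)^2g_{\mathbb S^{n-1}},\qquad h_\varepsilon(r)=\varepsilon^2r+(1-\varepsilon^2)\,\varepsilon\tanh\frac r\varepsilon.
\]
The function $h_\varepsilon$ is odd, concave on $[0,\infty)$, and satisfies $\varepsilon^2<h_\varepsilon'\le1=h'_\varepsilon(0)$. So $g_\varepsilon$ is smooth and complete, its sectional curvature is nonnegative, and its asymptotic volume ratio is $\varepsilon^{2(n-1)}$. Let $\Omega=\{r<\frac\pi2\}$. We claim that $\ld_j(\Omega)\to(2j-1)^2$ as $\varepsilon\to0$.

The eigenvalues belonging to nonconstant spherical harmonics are at least $(n-1)h_\varepsilon(\frac\pi2)^{-2}$, which tends to infinity. The radial eigenvalues $\ld_j^\varepsilon$ are the min-max values of
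\[
\int_0^{\pi/2}f'^2w_\varepsilon\,dr\Big/\int_0^{\pi/2}f^2w_\varepsilon\,dr,\qquad f(\tfrac\pi2)=0,\qquad w_\varepsilon=(h_\varepsilon/\varepsilon)^{n-1}.
\]
The weights $w_\varepsilon$ are increasing and uniformly bounded, and they tend to $1$ locally uniformly on $(0,\frac\pi2]$. The test functions $\cos(2i-1)r$, $i\le j$, give $\limsup\ld_j^\varepsilon\le(2j-1)^2$. For a normalized $i$-th radial eigenfunction $f$, the monotonicity of $w_\varepsilon$ gives
\[
w_\varepsilon(r)f(r)^2\le2\int_r^{\pi/2}\abs{ff'}w_\varepsilon\le2\sqrt{\ld_i^\varepsilon},
\]
so no mass concentrates at $r=0$. Along subsequences, the first $j$ radial eigenfunctions therefore converge, weakly in $H^1(\delta,\frac\pi2)$ for each $\delta>0$, to $L^2$-orthonormal functions in $H^1(0,\frac\pi2)$ which vanish at $\frac\pi2$. Lower semicontinuity of the energy on their span gives $\liminf\ld_j^\varepsilon\ge(2j-1)^2$. This proves the claim and the theorem.
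\end{proof}

\section{Subadditivity and the case of equality}\label{pf:line}

We begin with manifolds that contain a line. Here two spectral subspaces can be placed side by side in frequency.

\begin{proof}[Proof of Theorem \ref{thm:line}]
By the splitting theorem \cite{CG}, $M=\R\times N$. Let $x$ be the coordinate on $\R$, and put $\alpha=\sqrt{\ld_k(\Omega)}$, $\beta=\sqrt{\ld_l(\Omega)}$ and $\gamma=\alpha+\beta$. Let $u$ and $v$ belong to the complex spans of the first $k$ and of the first $l$ eigenfunctions respectively, and define
\[
f=e^{i\beta x}u+e^{-i\alpha x}v\in H_0^1(\Omega;\mathbb C).
\]
Let $U(\xi,\cdot)$ and $V(\xi,\cdot)$ be the unitary Fourier transforms in $x$ of $e^{i\beta x}u$ and $e^{-i\alpha x}v$. With integrals over $\R\times N$,
\begin{align*}
Q_{\alpha^2}(u)&=\int(\xi-\gamma)(\xi+\alpha-\beta)\abs U^2+\abs{\n_NU}^2,\\
Q_{\beta^2}(v)&=\int(\xi+\gamma)(\xi+\alpha-\beta)\abs V^2+\abs{\n_NV}^2,\\
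Q_{\gamma^2}(f)&=\int(\xi^2-\gamma^2)\abs{U+V}^2+\abs{\n_N(U+V)}^2.
\end{align*}
Observe that
\[
\frac\gamma\alpha(\xi+\alpha-\beta)-(\xi+\gamma)=\frac\beta\alpha(\xi-\gamma),\qquad
\frac\gamma\beta(\xi+\alpha-\beta)-(\xi-\gamma)=\frac\alpha\beta(\xi+\gamma).
\]
It follows that
\begin{equation}\label{square}
\begin{aligned}
\frac\gamma\alpha Q_{\alpha^2}(u)&+\frac\gamma\beta Q_{\beta^2}(v)-Q_{\gamma^2}(f)\\
&=\frac1{\alpha\beta}\int\abs{\beta(\xi-\gamma)U-\alpha(\xi+\gamma)V}^2+\abs{\n_N(\beta U-\alpha V)}^2.
\end{aligned}
\end{equation}
Since $Q_{\alpha^2}(u)\le0$ and $Q_{\beta^2}(v)\le0$, we conclude that $Q_{\gamma^2}(f)\le0$.

If $f=0$, then $V=-U$ and the right side of \eqref{square} vanishes. Thus $(\xi+\alpha-\beta)U=0$, and so $u=v=0$. The functions $f$ therefore form a space of complex dimension $k+l$, which proves \eqref{ineq:line}.

Finally, on $(0,R)\times\mathbb S^{n-1}\subset\R\times\mathbb S^{n-1}$ with $R$ large we have $\sqrt{\ld_j}=j\pi/R$ for $j\le k+l$, and equality holds.
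\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nine}]
The inequality is the case $m=1$ of Theorem \ref{thm:main}, and the last assertion is \eqref{model}. Suppose that $\Omega$ is connected and, after rescaling, that $\ld_k(\Omega)=1$ and $\ld_{k+1}(\Omega)=9$. By Theorem \ref{thm:line}, $M$ contains no line.

\emph{Step 1: an explicit eigenfunction.} Take $\alpha=\beta=3$ in \eqref{def:G}, and let $u_1,\dots,u_k$ be the first $k$ orthonormal eigenfunctions. As in \cite{HSZZ}, we translate the multiplier until its matrix becomes singular. The symmetric matrix $\big(\int G(b-z)u_iu_j\big)_{i,j\le k}$ depends continuously on $z$. It equals $-I$ for very negative $z$ and $\frac13I$ for large $z$. So it is singular for some $z$, and we may assume $z=0$.

We obtain $f\ne0$ in the span of $u_1,\dots,u_k$ such that $G(b)f$ is orthogonal to this span. By Lemma \ref{lem:form},
\[
0\le Q_9(G(b)f)\le Q_1(f)\le0.
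\]
Hence $-\Delta f=f$ in $\Omega$, and all four terms on the right of \eqref{identity} vanish. The third shows that $f=0$ on $\{b>\frac\pi2\}$. The first, together with the equation, shows that $f=0$ on $\{b<0\}$. The second shows that $f/\cos b$ is locally constant on $\{0<b<\frac\pi2\}$.

Let $W$ be a component of this set on which $f=a\cos b$ with $a\ne0$. It is bounded, since $f=0$ outside $\Omega$. The vanishing of the fourth term, \eqref{Spositive} and $\Delta b\ge0$ give $\Delta b=0$ in $W$. So $b$ is smooth in $W$, and Bochner's formula shows that $\n b$ is parallel there.

\emph{Step 2: a cylindrical end.} The sets $W\cap\{\delta\le b\le\frac\pi2-\delta\}$ are compact. Hence the flow of $\n b$ identifies $W$ isometrically with $N\times(0,\frac\pi2)$, where $N=W\cap\{b=\frac\pi4\}$ is closed, connected and totally geodesic. Define
\[
\Psi:N\times\R\to M,\qquad\Psi(p,t)=\exp_p\big((t-\tfrac\pi4)\n b(p)\big).
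\]
For $t\ge\frac\pi4$, the curve $\Psi(p,\cdot)$ is the ray from $p$ along which $b$ increases at unit speed. Thus $b(\Psi(p,t))=t$ for all $t>0$. These rays minimize the distance from $N$, so they are disjoint and have no focal points.

Along them, the second fundamental form $A$ and the mean curvature $H$ of the parallel hypersurfaces satisfy $H'\le-\abs A^2\le-H^2/(n-1)$, with $H=0$ initially. A negative value of $H$ would lead to blow-up in finite time. Hence $H\equiv0$ and $A\equiv0$. Therefore $\Psi$ maps $N\times(0,\infty)$ isometrically onto an open set $\mathcal U$, and $\partial\mathcal U=\Psi(N\times\{0\})$. The set $M\setminus\mathcal U$ is compact, for otherwise $M$ would have two ends and would contain a line.

\emph{Step 3: $\mathcal U$ is dense.} Let $x\notin\mathcal U$. A ray from $x$ along which $b$ increases at unit speed eventually stays in $\mathcal U$. It enters $\mathcal U$ at the level $b=0$ and then meets $N$. Hence $b(x)\le0$ and $d(x,N)=\frac\pi4-b(x)$. A shortest geodesic from $N$ to $x$ is normal to $N$, so $x=\Psi(p,b(x))$ for some $p\in N$.

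Suppose that $b(x)<0$. Then $\Psi(p,0)$ lies strictly before the cut point of $N$ on this geodesic. Consequently $\Psi$ is a diffeomorphism near $(p,0)$, and $d(\Psi(p',t),N)=\frac\pi4-t$ there. For small $t<0$ such points cannot lie in $\mathcal U$, so $b\circ\Psi=t$ near $(p,0)$. In these coordinates $f=a\cos t$ for $t>0$ and $f=0$ for $t<0$. This is impossible for a function in $H^1$. Thus $b(x)=0$, and $M=\Psi(N\times[0,\infty))$.

\emph{Step 4: conclusion.} At the points of $N\times\{0\}$ the differential of $\Psi$ is an isometry. Hence a point $y\in\partial\mathcal U$ has finitely many preimages in $N\times\{0\}$. Up to a null set, a small ball $B_y(r)$ is a disjoint union of images of half-neighborhoods of these preimages, each of volume $(\frac12+o(1))\omega_nr^n$. So there are exactly two preimages, which we denote by $(p,0)$ and $(\iota p,0)$.

Since the two half-neighborhoods have disjoint images, the two vectors $\partial_t\Psi$ at $y$ are opposite. Uniqueness of geodesics gives $\Psi(p,-t)=\Psi(\iota p,t)$. This formula shows that the fixed point free involution $\iota$ is smooth. It is an isometry because it preserves the isometric immersion $\Psi(\cdot,0)$. Thus $\Psi$ identifies $M$ with a twisted cylinder, on which $b=\abs t$ and $f=a\cos t\cdot\chi_{T_{\pi/2}}$.

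The eigenfunction $f$ does not change sign and $\Omega$ is connected. So $f$ is the first eigenfunction, $k=1$, and $f$ has no zeros in $\Omega$. It follows that $\Omega=T_{\pi/2}$ up to a null set.
\end{proof}

\section{Proof of the Cheng--Yang type inequality}\label{pf:AVR}

In this section $\theta=\AVR>0$. We write $\ld_j=\ld_j(\Omega)$, and $u_1,u_2,\dots$ is a corresponding orthonormal basis of eigenfunctions. We use the classical sum rule behind \eqref{PPW} (see Harrell and Stubbe \cite{HS}) and average it over a family of multipliers, as Laptev \cite{Laptev} did with plane waves. Our multipliers are heat kernels. The volume growth enters only through the following uncertainty principle.

\begin{lem}\label{lem:spread}
For $0<\delta<1$, put
\begin{equation}\label{def:tau}
\tau=\frac{n(1-\delta^2)}{8\ld_l\,\delta},\qquad X=e^{-\delta}\,\frac{1+\delta}{1-\delta}.
\end{equation}
Then every $f$ in the span of $u_1,\dots,u_l$ satisfies
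\[
\sup_{x\in M}\int p_\tau(x,y)f(y)^2\,dy\le\theta^{-1}(4\pi\tau X)^{-\frac n2}\norm f_2^2.
\]
\end{lem}

\begin{proof}
Let $\norm f_2=1$ and $t=n\delta/(4\ld_l)$. We can write $f=e^{t\Delta_\Omega}h$, where $\Delta_\Omega$ is the Dirichlet Laplacian and $\norm h_2^2\le e^{2t\ld_l}=e^{n\delta/2}$. By the maximum principle, $\abs f\le P_t\abs h$. Lemma \ref{lem:hyper} with $\sigma_1=\frac12$ and $\sigma_0=\frac{1-\delta}2$ gives
\[
\norm{f^2}_{1/(1-\delta)}\le\theta^{-\delta}\Big(\frac{e\ld_l}{2\pi n}\Big)^{\frac{n\delta}2}e^{n\psi(\frac{1-\delta}2)}.
\]
The same lemma with $\sigma_1=1-\delta$ and $\sigma_0=0$ gives
\[
\norm{P_\tau}_{L^{1/(1-\delta)}\to L^\infty}\le\big[\theta(4\pi\tau)^{\frac n2}\big]^{-(1-\delta)}\delta^{\frac{n\delta}2}.
\]
Multiplying these bounds, we find that $P_\tau(f^2)\le\theta^{-1}(4\pi\tau)^{-\frac n2}e^{\frac n2\Phi}$, where
\[
\Phi=\delta\log\frac{2e\ld_l\tau\delta}n+2\psi\Big(\frac{1-\delta}2\Big).
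\]
Now $2\ld_l\tau\delta/n=(1-\delta^2)/4$ and
\[
2\psi\Big(\frac{1-\delta}2\Big)=\delta\log4+(1-\delta)\log(1-\delta)-(1+\delta)\log(1+\delta).
\]
Hence $\Phi=\delta+\log(1-\delta)-\log(1+\delta)=-\log X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AVR}]
As $\delta$ runs through $(0,1)$, the number $X$ in \eqref{def:tau} takes every value in $(1,\infty)$. We choose $\delta$ so that
\begin{equation}\label{choice}
X^{\frac n2}=\frac{4k}{\theta\,l}.
\end{equation}
Put $\Pi_j(x,y)=\sum_{i\le j}u_i(x)u_i(y)$ and $\rho(x)=\Pi_l(x,x)$.

For $\varphi\in C^\infty(M)$ let $\varphi_{ij}=\int\varphi u_iu_j$. Testing the equation of $u_j$ with $\varphi^2u_j$ gives
\[
\int\abs{\n\varphi}^2u_j^2=Q_{\ld_j}(\varphi u_j)=\sum_{i=1}^\infty(\ld_i-\ld_j)\varphi_{ij}^2.
\]
Sum this over $j\le l$. The terms with $i\le l$ cancel, and those with $l<i\le k$ are nonnegative. By Parseval's identity,
\[
(\ld_{k+1}-\ld_l)\Big(\int\varphi^2\rho-\sum_{i\le k,\;j\le l}\varphi_{ij}^2\Big)\le\int\abs{\n\varphi}^2\rho.
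\]
Take $\varphi=p_{\tau/2}(\cdot,z)$ and integrate over $z\in M$. The semigroup property and \eqref{heat-energy} yield
\begin{equation}\label{sumrule}
(\ld_{k+1}-\ld_l)(\mathcal A-\mathcal B)\le\frac n\tau\,\mathcal A,
\end{equation}
where
\[
\mathcal A=\int p_\tau(x,x)\rho(x)\,dx,\qquad\mathcal B=\iint\Pi_k(x,y)\Pi_l(x,y)p_\tau(x,y)\,dx\,dy.
\]

We claim that $\mathcal B\le\mathcal A/2$. First, $\iint\Pi_k^2=k$. Next, $p_\tau(x,y)\le\frac12\big(p_\tau(x,x)+p_\tau(y,y)\big)$, because the heat kernel is positive definite. By the Cauchy--Schwarz inequality and symmetry in $x$ and $y$,
\[
\mathcal B^2\le k\iint\Pi_l^2\,p_\tau^2\le k\int p_\tau(x,x)\Big(\int p_\tau(x,y)\Pi_l(x,y)^2dy\Big)dx.
\]
For fixed $x$, the function $\Pi_l(x,\cdot)$ lies in the span of $u_1,\dots,u_l$ and has squared norm $\rho(x)$, so Lemma \ref{lem:spread} applies to the inner integral. Moreover, \eqref{heat} gives $\mathcal A\ge l(4\pi\tau)^{-n/2}$. Therefore, by \eqref{choice},
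\[
\mathcal B^2\le\frac k\theta\,(4\pi\tau X)^{-\frac n2}\mathcal A\le\frac k{\theta\,l}X^{-\frac n2}\mathcal A^2=\frac{\mathcal A^2}4,
\]
as claimed. Now \eqref{sumrule} and \eqref{def:tau} give
\[
\ld_{k+1}-\ld_l\le\frac{2n}\tau=16\,\ld_l\,\frac\delta{1-\delta^2}.
\]

It remains to check that $\delta/(1-\delta^2)\le X-1$, that is, $1+\delta-\delta^2\le e^{-\delta}(1+\delta)^2$. Since $e^{-\delta}\ge1-\delta+\delta^2/3$ on $(0,1)$ and $(1+\delta)^2\ge3\delta$, we have
\[
e^{-\delta}(1+\delta)^2\ge1+\delta-\delta^2-\delta^3+\frac{\delta^2}3(1+\delta)^2\ge1+\delta-\delta^2.
\]
Together with \eqref{choice}, this proves \eqref{ineq:AVR}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AVR}]
Inequality \eqref{ineq:CY-AVR} follows from \eqref{ineq:AVR} with $l=1$. For \eqref{ineq:PPW-AVR}, put $y=\frac2n\log\frac4\theta$. We must show that $\ld_{k+1}/\ld_k\le1+20y$. If $y\ge\frac25$, this follows from \eqref{ineq:nine}. If $y<\frac25$, then $e^y-1\le\frac54y$ by convexity, since $e^{2/5}<\frac32$, and we apply \eqref{ineq:AVR} with $l=k$.
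\end{proof}

\end{document}
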